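\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\mathcal H}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Interpolating sequences without the complete Pick property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that separation and the Carleson measure condition characterize the interpolating sequences for the multiplier algebra of every space with the scalar Pick property. This was known for complete Pick spaces. It is enough that Pick problems with two nodes be solvable, and then we obtain a linear interpolation operator with a norm bound that is optimal up to the factor $2e$. More generally, if separation is measured by multipliers, it is enough to solve two-node problems with one node fixed and with a bounded loss. No unbounded loss can be allowed.
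\end{abstract}

\section{Introduction}

Throughout, $\h$ is a Hilbert space of functions on a set $X$ with reproducing kernel $k(z,w)=k_w(z)$. We assume that no $k_w$ is zero, and put $\hat k_w=k_w/\|k_w\|$. For $\varphi$ in the multiplier algebra $\Mult(\h)$, we write $M_\varphi$ for the multiplication operator and $\|\varphi\|_M$ for its norm. The space and the algebra each give a way to measure distance in $X$:
\[
d(z,w)=\sqrt{1-|\la \hat k_z,\hat k_w\ra|^2},\qquad
\rho(z,w)=\sup\{|\varphi(z)|:\ \|\varphi\|_M\le1,\ \varphi(w)=0\}.
\]
One always has $\rho\le d$. For the Hardy space $H^2$, both are the pseudohyperbolic metric of the disc $\D$.

We are concerned with the following conditions on a finite or infinite sequence $(\lambda_i)$ in $X$.
\begin{itemize}
\item[(IM)] The map $\varphi\mapsto(\varphi(\lambda_i))$ takes $\Mult(\h)$ onto $\ell^\infty$. We then call the sequence \emph{interpolating}.
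\item[(IH)] The map $f\mapsto(\la f,\hat k_{\lambda_i}\ra)$ is a bounded surjection from $\h$ to $\ell^2$.
\item[(C)] There is $c$ such that $\sum_i|f(\lambda_i)|^2/k(\lambda_i,\lambda_i)\le c\|f\|^2$ for all $f\in\h$.
\item[(S)] $\inf_{i\ne j}d(\lambda_i,\lambda_j)>0$.
\item[(MS)] $\inf_{i\ne j}\rho(\lambda_i,\lambda_j)>0$.
\item[(SS)] There are $\delta>0$ and multipliers $\theta_i$ with $\|\theta_i\|_M\le 1$, $\theta_i(\lambda_i)=\delta$, and $\theta_i(\lambda_j)=0$ for $j\ne i$.
\end{itemize}
The best constant in the Carleson condition (C) is the norm of the Grammian $G=[\la\hat k_{\lambda_i},\hat k_{\lambda_j}\ra]$ on $\ell^2$. From now on $\delta$ denotes the best constant in (SS). In every space, (IM) $\Rightarrow$ (IH) $\Rightarrow$ (S+C); see \cite[Chapter 9]{AM}.

For $H^2$ these last three conditions are equivalent, by the theorems of Carleson \cite{Car} and Shapiro and Shields \cite{SS}. Bishop \cite{Bis} and Marshall and Sundberg \cite{MS} proved the same for the Dirichlet space, and B\"oe \cite{Boe} for a larger class of spaces. Aleman, Hartz, M\textsuperscript{c}Carthy and Richter \cite[Theorem 1.1]{AHMR} then proved (S+C) $\Rightarrow$ (IM) for all irreducible complete Pick kernels. This settled, for that class, a conjecture of Seip \cite[p.~33]{Seip}. Their proof uses the Marcus--Spielman--Srivastava theorem \cite{MSS}. Hartz \cite{Har} gave a second proof by establishing the column-row property. Later work treats simple interpolation \cite{CDH} and pairs of spaces \cite{Tsi}, again in the presence of a complete Pick kernel.

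Both proofs solve a vector-valued Pick problem on the whole sequence, so both need the \emph{complete} Pick property. With the scalar Pick property it is known that (IH) $\Rightarrow$ (IM) and that (S+C) $\Rightarrow$ (SS) \cite[Theorems 9.19 and 9.43]{AM}. To our knowledge, (S+C) $\Rightarrow$ (IM) has remained open in that setting. We prove it under a weaker assumption. Say that $k$ has the \emph{two-point Pick property} if $\rho=d$. Every scalar Pick kernel has this property.

\begin{theorem}\label{A}
If $k$ has the two-point Pick property, then {\rm (S+C)}, {\rm (IH)} and {\rm (IM)} are equivalent. When they hold, there is a linear map $T:\ell^\infty\to\Mult(\h)$ with $(Tw)(\lambda_i)=w_i$ for all $i$ and
\begin{equation}\label{bound}
\|T\|\le 2e\,\frac{\|G\|}{\delta}.
\end{equation}
If $0<\eps<1$ and $d(\lambda_i,\lambda_j)\ge\eps$ for $i\neq j$, then $\delta\ge\eps^{(\|G\|-1)/(1-\eps^2)}$.
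\end{theorem}

No irreducibility is assumed. In Section \ref{sharp} we show that the quantity $\|G\|/\delta$ is attained in $H^2$, and that the factor $2e$ cannot be replaced by $1$. In Section \ref{appl} we show that the finite energy space of every electrical network has the two-point Pick property, although it need not have the Pick property.

Our second theorem makes no Pick assumption. A kernel is \emph{normalized at} $z_0$ if $k_{z_0}=1$. In that case $1/k(w,w)=1-d(z_0,w)^2$, so (C) says that $\sum_i(1-d(z_0,\lambda_i)^2)\delta_{\lambda_i}$ is a Carleson measure, where $\delta_\lambda$ is the point mass at $\lambda$. We show that the necessary conditions (S+C) become sufficient, for every kernel, when $d$ is replaced by $\rho$.

\begin{theorem}\label{B}
Let $k$ be any kernel that is normalized at $z_0$.

{\rm (a)} Suppose that $(\lambda_i)$ satisfies {\rm (MS)} and
\begin{equation}\label{rhoC}
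\sum_i\big(1-\rho(z_0,\lambda_i)^2\big)|f(\lambda_i)|^2\le A\|f\|^2,\qquad f\in\h.
\end{equation}
Then $(\lambda_i)$ is interpolating, and it has a linear interpolation operator of norm at most $8eA/\delta$.

{\rm (b)} Suppose that for some constant $L$,
\[
\tag{P} 1-\rho(z_0,w)^2\le L\big(1-d(z_0,w)^2\big),\qquad w\in X.
\]
Then a sequence is interpolating if and only if it satisfies {\rm (MS)} and {\rm (C)}.
\end{theorem}

The constant $L$ in (P) cannot be replaced by a function of $w$ that tends to infinity, however slowly. In fact, (P) is necessary as well as sufficient within a standard class of kernels.

\begin{theorem}\label{Cthm}
Let $k(z,w)=\sum_{n\ge0}a_n(z\bar w)^n$ converge on $\D\times\D$, where $1=a_0\le a_1\le a_2\le\cdots$. Then {\rm (MS)} and {\rm (C)} together imply {\rm (IM)} if and only if {\rm (P)} holds with $z_0=0$, and this happens if and only if $(a_n)$ is bounded.
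\end{theorem}

The proofs of Theorems \ref{A} and \ref{B} use neither \cite{MSS} nor the column-row property. They rest on an operator version of P.~Jones's interpolation formula for $H^\infty$ \cite{Jon}, in the form given by Vinogradov, Gorin and Hru\v s\v c\"ev \cite{VGH}. That formula requires the points to be ordered by modulus. Our main observation is that, in general, the Carleson condition itself produces a suitable ordering.

\section{Background}

\subsection{Multipliers and Pick properties}

A function $\varphi$ is a multiplier of norm at most $t$ exactly when $(t^2-\varphi(z)\overline{\varphi(w)})k(z,w)$ is positive semi-definite. Hence closed balls of $\Mult(\h)$ are compact for pointwise convergence. In particular, the suprema defining $\rho$ and $\delta$ are attained. On such balls, pointwise convergence implies weak operator convergence of the multiplication operators. See \cite{AM} for these facts.

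The kernel has the (scalar) \emph{Pick property} if positivity of a finite matrix $[(1-w_i\bar w_j)k(\lambda_i,\lambda_j)]$ always yields a contractive multiplier with $\varphi(\lambda_i)=w_i$. The \emph{complete} Pick property asks the same for matrix-valued data. For two nodes $z,w$ and data $a,0$, the matrix is positive if and only if $|a|\le d(z,w)$. This gives $\rho\le d$, with equality for Pick kernels. By von Neumann's inequality, composition with an automorphism of $\D$ preserves contractive multipliers. It follows that $\rho$ is symmetric, and that $\rho=d$ is the Pick property restricted to two nodes.

We call a multiplier $F$ \emph{accretive} if $\re\la Ff,f\ra\ge0$ for all $f\in\h$. Then $\re F\ge0$ on $X$, and $tI+M_F$ is invertible for all $t>0$. If $U$ is an operator with $\|I-U\|\le1$, then expanding $\|x-Ux\|^2\le\|x\|^2$ gives
\begin{equation}\label{acc}
\|Ux\|^2\le2\re\la Ux,x\ra .
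\end{equation}
So $u$ is accretive whenever $\|1-u\|_M\le1$.

\subsection{Rows and columns}

We say that $(\lambda_i)$ satisfies (RC) \emph{with constant} $C$ if there are multipliers $\varphi_i$ such that
\[
\tag{RC}\varphi_i(\lambda_i)=1,\qquad \sum_i\|M_{\varphi_i}f\|^2\le C\|f\|^2,\qquad \sum_i\|M_{\varphi_i}^*f\|^2\le C\|f\|^2
\]
for all $f\in\h$. The function $\varphi_i$ is not required to vanish at the other points. Part (a) of the next lemma is the product of a row, a diagonal and a column that appears in \cite[Section 3]{AHMR}.

\begin{lemma}\label{rc}
{\rm (a)} Let $(\varphi_i)$ be as in {\rm (RC)}. Then $\sum_i|\varphi_i(x)|^2\le C$ for all $x\in X$. If $\|\psi_i\|_M\le K$ for all $i$, then $\sum_i\psi_i\varphi_i^2$ converges pointwise to a multiplier of norm at most $CK$.

{\rm (b)} If every finite subsequence of $(\lambda_i)$ satisfies {\rm (RC)} with constant $C$, then so does $(\lambda_i)$.
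\end{lemma}

\begin{proof}
(a) The first claim is the last inequality in (RC) for $f=\hat k_x$. It gives the pointwise convergence. For finite sums,
\[
\Big|\Big\la\sum_i\psi_i\varphi_i^2f,g\Big\ra\Big|\le K\sum_i\|M_{\varphi_i}f\|\,\|M_{\varphi_i}^*g\|\le CK\|f\|\,\|g\|,
\]
and the norm bound passes to the pointwise limit.

(b) Choose $\varphi_1^{(n)},\dots,\varphi_n^{(n)}$ for the first $n$ points, and put $\varphi_i^{(n)}=0$ for $i>n$. All these multipliers have norm at most $\sqrt C$. Along a subnet, $\varphi_i^{(n)}$ converges pointwise for every $i$. The operators and their adjoints then converge in the weak operator topology, and the inequalities persist because the norm of $\h$ is weakly lower semicontinuous.
\end{proof}

We also need a lemma of K.~Ball (see \cite{BT}), whose short proof we recall.

\begin{lemma}\label{ball}
Let $[a_{ji}]$ be a finite or countable matrix with non-negative entries, zero diagonal, and $\sum_ia_{ji}\le1$ for all $j$. For each integer $r\ge1$, the index set can be split into at most $r$ classes so that $\sum_{i\in S}a_{ji}\le2/r$ for each class $S$ and each $j\in S$.
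\end{lemma}

\begin{proof}
By a diagonal argument we may assume that the size $n$ is finite, and that $n\ge2$. We may increase the off-diagonal entries until all row sums equal $1$. Since there are only finitely many partitions, approximation lets us assume also that all off-diagonal entries are positive. The Perron--Frobenius theorem then gives $\pi_j>0$ with $\sum_i\pi_ia_{ij}=\pi_j$.

Put $b_{ij}=\pi_ia_{ij}+\pi_ja_{ji}$, so that $\sum_ib_{ij}=2\pi_j$. Among partitions into $r$ possibly empty classes, choose one that minimizes the sum of $b_{ij}$ over pairs in a common class. Moving $j$ out of its class $S$ cannot lower this sum. Hence $\pi_j\sum_{i\in S}a_{ji}\le\sum_{i\in S}b_{ij}\le2\pi_j/r$.
\end{proof}

\section{The proofs of Theorems \ref{A} and \ref{B} and some remarks}

We first reduce interpolation to (RC). This step is modelled on Varopoulos's work on uniform algebras \cite{Var}, from which the averaging argument is taken.

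\begin{proposition}\label{red}
In any space $\h$, a sequence is interpolating if and only if it satisfies {\rm (MS)} and {\rm (RC)}. If $C$ is the constant in {\rm (RC)}, then there is a linear interpolation operator of norm at most $C/\delta$.
\end{proposition}

\begin{proof}
Suppose the sequence is interpolating. By the open mapping theorem there is $M$ such that all data bounded by $1$ can be interpolated with norm at most $M$. This gives (MS). For $s\in\{-1,1\}^n$ choose $F_s$ with $\|F_s\|_M\le M$ and $F_s(\lambda_i)=s_i$ for $i\le n$. Put $\varphi_i=2^{-n}\sum_ss_iF_s$. Then $\varphi_i(\lambda_i)=1$, and by Bessel's inequality
\[
\sum_{i\le n}\|\varphi_if\|^2\le2^{-n}\sum_s\|F_sf\|^2\le M^2\|f\|^2.
\]
The same holds for the adjoints, so (RC) follows from Lemma \ref{rc}(b).

Conversely, assume (RC), and let $\rho(\lambda_i,\lambda_j)\ge\eps>0$ for $i\ne j$. Apply Lemma \ref{ball} with $r=\lceil4C\rceil$ and $a_{ji}=|\varphi_i(\lambda_j)|^2/C$ for $i\ne j$. For each class $S$ we obtain
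\[
\sum_{i\in S\setminus\{j\}}|\varphi_i(\lambda_j)|^2\le\tfrac12,\qquad j\in S.
\]
The operator $w\mapsto\big(\sum_{i\in S}w_i\varphi_i(\lambda_j)^2\big)_{j\in S}$ on $\ell^\infty(S)$ is thus within $1/2$ of the identity, and has an inverse of norm at most $2$. By Lemma \ref{rc}(a), all data on $S$ bounded by $1$ can be interpolated with norm at most $2C$. In particular, for each $j$ there is $\sigma_j$ with $\|\sigma_j\|_M\le2C$ that equals $1$ at $\lambda_j$ and vanishes at the other points of the class of $j$.

Fix $i$. For $j\ne i$ choose $\eta_j$ with $\eta_j(\lambda_j)=1$, $\eta_j(\lambda_i)=0$ and $\|\eta_j\|_M\le1/\eps$. Consider the product over all classes
\[
\prod_S\Big(1-\sum_{j\in S\setminus\{i\}}\eta_j\sigma_j\varphi_j^2\Big).
\]
Each factor equals $1$ at $\lambda_i$, and the factor belonging to $S$ vanishes at $\lambda_j$ for all $j\in S\setminus\{i\}$. By Lemma \ref{rc}(a), the product has norm at most $(1+2C^2/\eps)^r$. So (SS) holds. With $\theta_i$ as in (SS), define
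\begin{equation}\label{T}
Tw=\frac1\delta\sum_iw_i\theta_i\varphi_i^2 .
\end{equation}
Then $(Tw)(\lambda_j)=w_j$, and $\|T\|\le C/\delta$ by Lemma \ref{rc}(a).
\end{proof}

The next proposition is the operator version of Jones's construction. The inequality $\|I-U\|\le1$ is unchanged by taking adjoints, so one argument bounds both the column and the row.

\begin{proposition}\label{jones}
Let $u_1,\dots,u_n$ be multipliers with $\|1-u_i\|_M\le1$ and $u_i(\lambda_i)=1$, and let $B>0$. Suppose that every non-empty set $S\subseteq\{1,\dots,n\}$ contains an index $j$ with
\begin{equation}\label{deg}
\sum_{i\in S}\re u_i(\lambda_j)\le B.
\end{equation}
Then $\lambda_1,\dots,\lambda_n$ satisfy {\rm (RC)} with constant $2eB$.
\end{proposition}

\begin{proof}
Apply the hypothesis to the full index set, place the resulting index last, and repeat with the indices that remain. After this renumbering, the sums $F_j=u_1+\dots+u_j$ satisfy $\re F_j(\lambda_j)\le B$ for all $j$. Put $a=1/(2B)$, $E_0=1$ and $E_j=\exp(-aF_j)$.

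Let $U$ be an operator with $\|I-U\|\le1$. For $t\ge0$ the operator $e^{-tU}=e^{-t}e^{t(I-U)}$ is a contraction, so $\|Ue^{-tU}x\|$ is non-increasing in $t$. By \eqref{acc},
\[
\|x\|^2-\|e^{-aU}x\|^2=\int_0^a2\re\la Ue^{-tU}x,e^{-tU}x\ra\,dt\ \ge\ a\|Ue^{-aU}x\|^2 .
\]
Take $U=M_{u_j}$ and $x=M_{E_{j-1}}f$. Then take $U=M_{u_j}^*$ and $x=M_{E_{j-1}}^*f$. Since multiplication operators commute, we get
\begin{align*}
a\|M_{u_jE_j}f\|^2&\le\|M_{E_{j-1}}f\|^2-\|M_{E_j}f\|^2,\\
a\|M_{u_jE_j}^*f\|^2&\le\|M_{E_{j-1}}^*f\|^2-\|M_{E_j}^*f\|^2 .
\end{align*}
In each line the right-hand sides sum over $j$ to at most $\|f\|^2$. Also $|E_j(\lambda_j)|^{-2}\le e^{2aB}=e$. So the functions $\varphi_j=u_jE_j/E_j(\lambda_j)$ satisfy (RC) with constant $e/a=2eB$.
\end{proof}

It remains to derive \eqref{deg} from the Carleson condition.

\begin{proof}[Proof of Theorem \ref{A}]
Since $\rho=d$, conditions (S) and (MS) coincide. By Proposition \ref{red}, the equivalence and the bound \eqref{bound} follow once we show that (C) implies (RC) with constant $2e\|G\|$.

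We first reduce to a normalized kernel. The relation $k(x,y)\ne0$ is transitive. Indeed, suppose that $k(x,y)\ne0$ and $k(y,z)\ne0$, but $k(x,z)=0$. Then $\rho(x,z)=1$, so some contractive multiplier has $\varphi(x)=1$ and $\varphi(z)=0$. Its Pick matrix at $x,y$ has a zero on the diagonal, which forces $\varphi(y)=1$. In the same way $\varphi(z)=1$, a contradiction.

So $X$ splits into classes on which $k$ has no zeros, and $\h$ is the orthogonal sum of its restrictions to these classes. Each restriction has the two-point Pick property. If we have functions satisfying (RC) on each class with a common constant, then their extensions by zero satisfy (RC) on $X$ with that constant. We may therefore assume that $k$ has no zeros. Fix $z_0\in X$. Division by $\hat k_{z_0}$ is a unitary map of $\h$ onto a space whose kernel is normalized at $z_0$. It intertwines the multiplication operators and does not change $d$, $\rho$ or $\|G\|$. So we may assume that $k_{z_0}=1$, and in particular that $\|1\|=1$.

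Put $K_i=k(\lambda_i,\lambda_i)$ and $u_i=k_{\lambda_i}/K_i$, so that $u_i(\lambda_i)=1$. The usual identification of the extremal multiplier (compare \cite[Section 3]{Koj}) shows that $\|1-u_i\|_M\le1$. In detail, let $r=d(z_0,\lambda_i)=(1-1/K_i)^{1/2}$. Choose a contractive multiplier $b$ with $b(\lambda_i)=0$ and $b(z_0)=r$. In $\h$ we have $\|b\|\le1$, $\|1-u_i\|=r$ and $\la b,1-u_i\ra=r$. Hence $\|rb-(1-u_i)\|^2\le r^2-2r^2+r^2=0$, so $1-u_i=rb$.

For every finite non-empty set $S$ of indices,
\[
\sum_{j\in S}\frac1{K_j}\sum_{i\in S}u_i(\lambda_j)=\Big\|\sum_{i\in S}K_i^{-1/2}\hat k_{\lambda_i}\Big\|^2\le\|G\|\sum_{j\in S}\frac1{K_j}.
\]
Taking real parts, we see that some $j\in S$ satisfies \eqref{deg} with $B=\|G\|$. Proposition \ref{jones} and Lemma \ref{rc}(b) give (RC) with constant $2e\|G\|$.

The estimate for $\delta$ is proved as in \cite[Theorem 9.43]{AM}. Multiplying two-point extremal multipliers and passing to a pointwise limit gives
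\begin{equation}\label{prod}
\delta\ge\inf_i\prod_{j\ne i}d(\lambda_i,\lambda_j).
\end{equation}
Condition (C) for $f=\hat k_{\lambda_i}$ gives $\sum_{j\ne i}(1-d(\lambda_i,\lambda_j)^2)\le\|G\|-1$. By concavity, $\log x\ge\frac{1-x}{1-\eps^2}\log\eps^2$ for $\eps^2\le x\le1$. Apply this to $x=d(\lambda_i,\lambda_j)^2$ and sum over $j\ne i$.
\end{proof}

In Theorem \ref{B} we have no formula for the extremal multipliers, and we know their values only at $z_0$ and $\lambda_i$. The computation of an average is therefore replaced by a weak-type estimate, in the spirit of Kolmogorov's inequality for functions of positive real part. This suffices because \eqref{deg} asks for only one good index.

\begin{proof}[Proof of Theorem \ref{B}]
(a) Put $\rho_i=\rho(z_0,\lambda_i)$ and $m_i=1-\rho_i^2$. Since $\rho\le d$, we have $m_i\ge1/k(\lambda_i,\lambda_i)>0$. Choose contractive multipliers $b_i$ with $b_i(\lambda_i)=0$ and $b_i(z_0)=\rho_i$, and let $u_i=1-b_i$. Then $u_i(\lambda_i)=1$ and $0\le u_i(z_0)\le m_i$.

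Let $S$ be finite and non-empty, and put
\[
F=\sum_{i\in S}u_i,\qquad m=\sum_{i\in S}m_i,\qquad t=\min_{j\in S}\re F(\lambda_j).
\]
Then $F$ is accretive, $0\le F(z_0)\le m$, and $t\ge1$. There is $h\in\h$ with $(t+F)h=1$. Let $g=Fh=F/(t+F)$. Since $k_{z_0}=1=th+g$,
\[
\|g\|^2\le\re\la Fh,th+Fh\ra=\re\la g,1\ra=\frac{F(z_0)}{t+F(z_0)}\le\frac mt .
\]
For $j\in S$ we have $|F(\lambda_j)|\ge t$, and hence $|g(\lambda_j)|\ge1/2$. By \eqref{rhoC},
\[
\frac m4\le\sum_{j\in S}m_j|g(\lambda_j)|^2\le A\|g\|^2\le\frac{Am}t .
\]
Thus $t\le4A$, which is \eqref{deg} with $B=4A$. By Proposition \ref{jones} and Lemma \ref{rc}(b), (RC) holds with constant $8eA$. Now apply Proposition \ref{red}.

(b) Conditions (MS) and (C) are necessary in every space. Conversely, (P) and (C) give \eqref{rhoC} with $A=L\|G\|$.
\end{proof}

\begin{remark}
For a finite sequence and a normalized two-point Pick kernel, \eqref{T} reads
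\[
Tw(z)=\sum_jw_j\frac{\theta_j(z)}{\delta}\Big(\frac{k(z,\lambda_j)}{k(\lambda_j,\lambda_j)}\Big)^2\exp\Big(-\frac1{\|G\|}\sum_{i\le j}\frac{k(z,\lambda_i)-k(\lambda_j,\lambda_i)}{k(\lambda_i,\lambda_i)}\Big),
\]
with the points ordered as in Proposition \ref{jones}. This applies in particular to the Dirichlet and Drury--Arveson spaces.
\end{remark}

\begin{remark}
The splitting into classes in Proposition \ref{red} did not use (MS). So for a two-point Pick kernel, every sequence satisfying (C) is a union of at most $\lceil8e\|G\|\rceil$ interpolating sequences. Under (P), at most $\lceil32eL\|G\|\rceil$ are needed.
\end{remark}

\begin{remark}
If $k$ satisfies (P), then so does $kg$ for every bounded kernel $g$ normalized at $z_0$. Indeed, by the Schur product theorem, contractive multipliers for $k$ remain contractive for $kg$. At this level of generality (MS) cannot be replaced by (S). For example, the kernel $1+z\bar w$ on $\D$ satisfies (P), but its only multipliers are the constants.
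\end{remark}

\section{Sharpness}\label{sharp}

The \emph{interpolation constant} $M$ of a sequence is the least number such that all data bounded by $1$ can be interpolated with multiplier norm at most $M$. Every linear interpolation operator has norm at least $M$. The following standard example shows that \eqref{bound} is optimal apart from the factor $2e$.

\begin{example}\label{ring}
In $H^2$, take the points $r\zeta^j$, $1\le j\le N$, where $0<r<1$ and $\zeta=e^{2\pi i/N}$. The Grammian is circulant, with eigenvalues $N(1-r^2)r^{2l}/(1-r^{2N})$ for $0\le l<N$. The Blaschke product of the points is $b(z)=(z^N-r^N)/(1-r^Nz^N)$. Therefore
\[
\|G\|=\frac{N(1-r^2)}{1-r^{2N}},\qquad\delta=(1-r^2)|b'(r)|=r^{N-1}\|G\|.
\]
If $\varphi(r\zeta^j)=\zeta^{-j}$ for all $j$, then $N^{-1}\sum_l\zeta^l\varphi(\zeta^lz)$ is divisible by $z^{N-1}$ and equals $1$ at $r$. By the Schwarz lemma, $M\ge r^{1-N}=\|G\|/\delta$.
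\end{example}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Write $k=sg$, where $s(z,w)=(1-z\bar w)^{-1}$ and
\[
g(z,w)=1+\sum_{n\ge1}(a_n-a_{n-1})(z\bar w)^n .
\]
The kernel $g$ is positive semi-definite. By the Schur product theorem, $\Mult(\h)=H^\infty$ with equal norms, so $\rho$ is the pseudohyperbolic metric. Hence
\begin{equation}\label{ratio}
\frac{1-\rho(0,w)^2}{1-d(0,w)^2}=g(w,w),
\end{equation}
and this increases to $\sup_na_n$ as $|w|\to1$. So (P) holds exactly when $(a_n)$ is bounded, and then Theorem \ref{B} applies.

Suppose that $(a_n)$ is unbounded. For $N\ge2$ let $\Lambda_N$ be the set in Example \ref{ring} with $r=r_N=(1-1/N)^{1/2}$. Its Grammian for $s$ has norm at most $(1-e^{-1})^{-1}<2$. By the Schur product theorem, its Grammian for $k$ also has norm at most $2$. Distinct points of $\Lambda_N$ are at $\rho$-distance at least $\delta\ge r_N^{N-1}\ge e^{-1/2}$.

For fixed $z$, the function $\hat k_z$ is bounded on $\D$. Since $k(w,w)=Ng(r_N,r_N)$ on $\Lambda_N$,
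\[
\sum_{w\in\Lambda_N}|\la\hat k_z,\hat k_w\ra|^2\le\frac{\sup_\D|\hat k_z|^2}{g(r_N,r_N)}\longrightarrow0\qquad(N\to\infty).
\]
We can therefore choose $N_1<N_2<\cdots$ with two properties. First, $\Lambda_{N_j}$ is at $\rho$-distance at least $1/2$ from all earlier sets. Second, the block of the Grammian that pairs $\Lambda_{N_j}$ with the union of the earlier sets has Hilbert--Schmidt norm at most $2^{-j}$.

The union $\Lambda=\bigcup_j\Lambda_{N_j}$ satisfies (MS). Its Grammian is a bounded block diagonal matrix plus a Hilbert--Schmidt matrix, so (C) holds. But each $\Lambda_{N_j}$ contributes $1$ to $\sum_{w\in\Lambda}(1-|w|^2)$. So $\Lambda$ violates the Blaschke condition, and it is not interpolating for $H^\infty$.
\end{proof}

By letting $(a_n)$ increase slowly enough, we can make the ratio \eqref{ratio} tend to infinity as slowly as we wish.

Example \ref{ring} suggests the inequality $M\le\|G\|/\delta$, with constant $1$. It is false in the generality of Theorem \ref{A}.

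\begin{proposition}\label{notone}
There is a two-point Pick kernel on a set of five points for which the whole set has $M>\|G\|/\delta$.
\end{proposition}

\begin{proof}
Let $X=\{1,\dots,5\}$, $\omega=e^{i\pi/3}$ and $\tau>0$. Let $E$ be the Hermitian matrix with zero diagonal whose entries above the diagonal are $E_{j,j+1}=\omega$, $E_{15}=\tau\omega$, and $\tau^2\omega$ elsewhere. Then $\re(E_{xw}E_{wz}E_{zx})>0$ for all distinct $x,w,z$. Put $k=I+\eps E$.

We claim that $\rho=d$ when $\tau$ is fixed and $\eps>0$ is small. Fix $z\ne w$, write $d=d(z,w)$, and let
\[
\varphi(x)=1-\frac{k(x,w)k(w,z)}{k(x,z)},\qquad Q(x,y)=\big(d^2-\varphi(x)\overline{\varphi(y)}\big)k(x,y).
\]
Since $\varphi(w)=0$ and $\varphi(z)=d^2$, it suffices to show that $Q\ge0$. We have $Q(w,y)=d^2k(w,y)$ and $Q(z,y)=k(z,w)Q(w,y)$, so we may delete the row and column of $z$. For $x\notin\{z,w\}$ we have $\varphi(x)=1-\eps p_x$, where $p_x=E_{xw}E_{wz}/E_{xz}$ has positive real part. Also $d^2=1-O(\eps^2)$. The Schur complement of the entry $Q(w,w)=d^2$ is therefore $2\eps\diag(\re p_x)+O(\eps^2)$. It is positive for small $\eps$, which proves the claim.

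Conjugation by a diagonal unitary multiplies $E_{jl}$ by $\omega^{j-l}$ and turns $E$ into
\[
E'=P-\tau(e_1e_5^*+e_5e_1^*)+O(\tau^2),
\]
where $P$ is the adjacency matrix of the path $1,2,3,4,5$. The largest eigenvalue $\sqrt3$ of $P$ is simple, with unit eigenvector $v_j=\sin(j\pi/6)/\sqrt3$. Since $2v_1v_5=1/6$,
\[
\|G\|=1+\eps\big(\sqrt3-\tau/6+O(\tau^2)\big).
\]
By \eqref{prod}, $\delta\ge1-O(\eps^2)$.

Let $W=\diag((-1)^j)$. The Pick matrix for the data $(-1)^j$ gives $M^2(I+\eps E')\ge I+\eps WE'W$. Test this on $Wv$ and use $WE'W-E'=-2P+O(\tau^2)$ and $PWv=-\sqrt3\,Wv$. The result is
\[
M\ge1+\eps\big(\sqrt3+O(\tau^2)\big)+O(\eps^2).
\]
The $O(\tau^2)$ terms do not depend on $\eps$. Choosing first $\tau$ and then $\eps$ small gives $M>\|G\|/\delta$.
\end{proof}

\section{Applications and Questions}\label{appl}

We begin with a natural class of spaces covered by Theorem \ref{A}. Let $X$ be a connected, locally finite graph. Let $c(x,y)=c(y,x)$ be positive on the edges and zero otherwise, and let $q:X\to[0,\infty)$ be not identically zero. The \emph{energy space} of this network consists of all $f:X\to\C$ with
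\[
\|f\|^2=\sum_xq(x)|f(x)|^2+\frac12\sum_{x,y}c(x,y)|f(x)-f(y)|^2<\infty .
\]

\begin{proposition}\label{net}
Every energy space has the two-point Pick property. Consequently {\rm (S+C)}, {\rm (IH)} and {\rm (IM)} are equivalent in it.
\end{proposition}

\begin{proof}
First let $X$ be finite. The matrix of the quadratic form is positive definite and has non-positive off-diagonal entries. By a Neumann series, its inverse $k$ has non-negative entries, and so does the inverse of each principal submatrix. Since $X$ is connected, the entries of $k$ are strictly positive.

Fix $z\ne w$ and write $d=d(z,w)$. The function $v=k_z-k(w,z)k_w/k(w,w)$ is the reproducing kernel at $z$ of the subspace $\{f:f(w)=0\}$. Hence $v\ge0$. The same fact with $z$ and $w$ interchanged gives
\[
d^2k_z-v=\frac{k(w,z)}{k(w,w)}\Big(k_w-\frac{k(z,w)}{k(z,z)}k_z\Big)\ge0,
\]
with equality at $z$. Now we use the classical ground state identity, which is checked edge by edge: for real $u$ and complex $g$,
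\[
\|ug\|^2=\frac12\sum_{x,y}c(x,y)u(x)u(y)|g(x)-g(y)|^2+\la u|g|^2,u\ra .
\]
For $u=k_z$ the last term is $k(z,z)|g(z)|^2$. For $u=v$ it is $v(z)|g(z)|^2=d^2k(z,z)|g(z)|^2$. Since $0\le v\le d^2k_z$, it follows that $\|vg\|\le d\|k_zg\|$ for all $g$. So $v/(dk_z)$ is a contractive multiplier that vanishes at $w$ and equals $d$ at $z$.

If $X$ is infinite, exhaust it by finite connected subnetworks that contain $z$, $w$ and a point where $q>0$. Their norms increase to the norm of $\h$, so their kernels converge pointwise to $k$ \cite[Part I, \S9]{Aro}. The multipliers just constructed are bounded by $1$, so a subsequence converges pointwise to a function $\varphi$. Then $(1-\varphi(x)\overline{\varphi(y)})k(x,y)$ is positive semi-definite, $\varphi(w)=0$, and $\varphi(z)=d(z,w)$.
\end{proof}

\begin{example}
Energy spaces need not have the scalar Pick property. Let $X=\{0,1,2,3,4\}$ be a cycle with adjacency matrix $J$. Take $c=\eps$ on the edges and $q=1-2\eps$, so that $k=(I-\eps J)^{-1}=I+\eps J+O(\eps^2)$. Prescribe the values $w_j=i^j$ at $j=1,2,3,4$. Let $t$ be the least positive number for which
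\[
Q=[(t^2-w_j\bar w_l)k(j,l)]_{j,l=1}^4\ge0,
\]
and let $a$ be a unit null vector of $Q$. Then $t^2=1+O(\eps)$ and $Q=(t^2-1)I+\eps Y+O(\eps^2)$. Here $Y$ is Hermitian and tridiagonal, with zero diagonal and $Y_{j,j+1}=1+i$. The least eigenvalue of $Y$ is simple, with eigenvector $(e^{3\pi ij/4}\sin(j\pi/5))_j$. Up to scalar factors, $a$ tends to this vector as $\eps\to0$.

If $k$ were a Pick kernel, some $\varphi$ with $\|\varphi\|_M\le t$ would take the prescribed values. Its $5\times5$ Pick matrix would be positive, and would therefore annihilate $(0,a)$. The row indexed by $0$ gives
\[
t^2\sum_lk(0,l)a_l=\varphi(0)\sum_lk(0,l)\bar w_la_l,\qquad\text{where }|\varphi(0)|\le t.
\]
If this held along a sequence $\eps\to0$, then dividing by $\eps$ and passing to the limit would give $|1+e^{\pi i/4}|\le|1+e^{3\pi i/4}|$, which is false. So $k$ is not a Pick kernel for small $\eps$.

For infinite examples, attach any infinite network with $q=0$ at a single vertex. This does not change the kernel on the cycle, and the Pick property passes to restrictions.
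\end{example}

Propositions \ref{red} and \ref{jones} also give a sufficient condition that involves only $\rho$.

\begin{proposition}\label{gle}
Let $\h$ be arbitrary. If $(\lambda_i)$ satisfies {\rm (MS)} and the matrix $R=[(1-\rho(\lambda_i,\lambda_j)^2)^{1/2}]$ is bounded on $\ell^2$, then $(\lambda_i)$ is interpolating.
\end{proposition}

\begin{proof}
Consider the first $n$ points. Choose a symmetric matrix $[t_{ij}]$ of norm $\kappa\le\|R\|+1$ with $t_{ii}=1$ and $t_{ij}>R_{ij}$ for $i\ne j$. It has an eigenvector $a$ with positive entries and eigenvalue $\kappa$. For $i\ne j$ there is $b$ with $\|b\|_M<1$, $b(\lambda_i)=0$, $b(\lambda_j)\ge0$ and $1-b(\lambda_j)^2\le t_{ij}^2$. Then $v_{ij}=(1+b)/(1-b)$ is accretive, $v_{ij}(\lambda_i)=1$, and $v_{ij}(\lambda_j)\ge t_{ij}^{-2}$. Put $v_{ii}=1$ and
\[
v_i=\sum_j\frac{t_{ij}a_j}{\kappa a_i}v_{ij},\qquad u_i=\frac2{1+v_i}.
\]
Then $u_i(\lambda_i)=1$. Also $1-u_i$ is contractive, being the Cayley transform of the accretive multiplier $v_i$. Since $\re v_i(\lambda_j)\ge a_j/(\kappa a_it_{ij})$, we get
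\[
\sum_i|u_i(\lambda_j)|\le\frac{2\kappa}{a_j}\sum_it_{ij}a_i=2\kappa^2
\]
for all $j$. Now apply Proposition \ref{jones}, Lemma \ref{rc}(b) and Proposition \ref{red}.
\end{proof}

For example, suppose that the numbers $p_i=\prod_{j\ne i}\rho(\lambda_i,\lambda_j)$ are positive and $\sum_i(1-p_i)<\infty$. Then (MS) holds, and $R-I$ is Hilbert--Schmidt because $\sum_{j\ne i}R_{ij}^2\le-2\log p_i$. So the sequence is interpolating. This applies to $H^\infty(\Omega)$ for any bounded domain $\Omega\subseteq\C^n$, since that is the multiplier algebra of the Bergman space. For these algebras it weakens the condition $\sum_i(1-p_i)^{1/3}<\infty$, which Maletzki \cite{Mal} showed to be sufficient in dual uniform algebras. It does not settle the question of Berndtsson, Chang and Lin \cite{BCL} whether $\inf_ip_i>0$ suffices.

We have not determined the best numerical constant in Theorem \ref{A}. By Proposition \ref{notone} it lies in $(1,2e]$. We also do not know whether the scalar Pick property rules out an example like the one constructed there.

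\begin{question}
What is the best constant in \eqref{bound}? Does $M\le\|G\|/\delta$ hold for every kernel with the scalar Pick property?
\end{question}

\begin{thebibliography}{99}

\bibitem{AM} J. Agler and J. E. M\textsuperscript{c}Carthy, \emph{Pick Interpolation and Hilbert Function Spaces}, Grad. Stud. Math. 44, Amer. Math. Soc., 2002.

\bibitem{AHMR} A. Aleman, M. Hartz, J. E. M\textsuperscript{c}Carthy and S. Richter, Interpolating sequences in spaces with the complete Pick property, \emph{Int. Math. Res. Not.} (2019), 3832--3854; arXiv:1701.04885.

\bibitem{Aro} N. Aronszajn, Theory of reproducing kernels, \emph{Trans. Amer. Math. Soc.} 68 (1950), 337--404.

\bibitem{BCL} B. Berndtsson, S.-Y. A. Chang and K.-C. Lin, Interpolating sequences in the polydisc, \emph{Trans. Amer. Math. Soc.} 302 (1987), 161--169.

\bibitem{Bis} C. Bishop, Interpolating sequences for the Dirichlet space and its multipliers, preprint, 1994.

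\bibitem{Boe} B. B\"oe, An interpolation theorem for Hilbert spaces with Nevanlinna--Pick kernel, \emph{Proc. Amer. Math. Soc.} 133 (2005), 2077--2081.

\bibitem{BT} J. Bourgain and L. Tzafriri, Restricted invertibility of matrices and applications, in \emph{Analysis at Urbana II}, Cambridge Univ. Press, 1989, 61--107.

\bibitem{Car} L. Carleson, An interpolation problem for bounded analytic functions, \emph{Amer. J. Math.} 80 (1958), 921--930.

\bibitem{CDH} N. Chalmoukis, A. Dayan and M. Hartz, Simply interpolating sequences in complete Pick spaces, arXiv:2306.13602.

\bibitem{Har} M. Hartz, Every complete Pick space satisfies the column-row property, \emph{Acta Math.} 231 (2023); arXiv:2005.09614.

\bibitem{Jon} P. W. Jones, $L^\infty$ estimates for the $\bar\partial$ problem in a half-plane, \emph{Acta Math.} 150 (1983), 137--152.

\bibitem{Koj} K. Kojin, Isometric Gelfand transforms of complete Nevanlinna--Pick spaces, arXiv:2502.06240.

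\bibitem{Mal} M. P. Maletzki, Interpolating sequences for dual uniform algebras, arXiv:2607.23796.

\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.} 182 (2015), 327--350.

\bibitem{MS} D. Marshall and C. Sundberg, Interpolating sequences for the multipliers of the Dirichlet space, preprint, 1994.

\bibitem{Seip} K. Seip, \emph{Interpolation and Sampling in Spaces of Analytic Functions}, Univ. Lecture Ser. 33, Amer. Math. Soc., 2004.

\bibitem{SS} H. S. Shapiro and A. L. Shields, On some interpolation problems for analytic functions, \emph{Amer. J. Math.} 83 (1961), 513--532.

\bibitem{Tsi} G. Tsikalas, Interpolating sequences for pairs of spaces, arXiv:2210.14477.

\bibitem{Var} N. Th. Varopoulos, Ensembles pics et ensembles d'interpolation pour les alg\`ebres uniformes, and Sur la r\'eunion de deux ensembles d'interpolation d'une alg\`ebre uniforme, \emph{C. R. Acad. Sci. Paris S\'er. A} 272 (1971).

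\bibitem{VGH} S. A. Vinogradov, E. A. Gorin and S. V. Hru\v s\v c\"ev, Free interpolation in $H^\infty$ in the sense of P. Jones, \emph{Zap. Nauchn. Sem. LOMI} 113 (1981).

\end{thebibliography}

\end{document}
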